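\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Hy{\mathbb H}
\newcommand\inv{^{-1}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{step}{Step}

\begin{document}

\title[Euclidean factors and weights under regular maps]
{Euclidean factors and weights of Lie groups under regular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euclidean factor is monotone under coarse embeddings,
and under regular maps, between spaces of equal rank. If $X$ is a
symmetric space of noncompact type, $Y$ is a proper cocompact CAT(0)
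space of the same rank, and $X\times\R^p$ maps regularly to
$Y\times\R^q$, then $p\le q$. This was known in rank one, and in higher
rank for coarse embeddings into symmetric spaces and buildings with
$q=0$. The same conclusion holds for solvable targets such as $\Sol$,
and for factors of intermediate growth.

We also show that, under a regular map between triangulable Lie groups,
every weight of the source is a positive multiple of the pullback of a
weight of the target. As an application we find the exact number of
hyperbolic factors needed to receive a group $\Z^n\rtimes\Z^k$ with
diagonalizable action.
\end{abstract}

\maketitle

\section{Introduction and statements of results}
\label{sec:intro}

The inclusion of a finitely generated subgroup in a finitely generated
group may distort distances badly, but it is Lipschitz and injective.
Benjamini, Schramm and Tim\'ar \cite{BST} studied the corresponding
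class of maps between graphs.

\begin{defn}
A map between connected graphs of bounded degree is {\em regular} if it
is Lipschitz and its fibers have bounded cardinality. A map between
spaces quasi-isometric to such graphs is regular if the induced map of
graphs is.
\end{defn}

Every coarse embedding between such spaces is regular. Throughout, $P$
is a finitely generated amenable group and $Q$ is a connected graph of
bounded degree and subexponential growth. Either may be trivial. We
write $V_Q(n)$ for the largest volume of a ball of radius $n$ in $Q$,
and use the same notation for groups. We write $f\preccurlyeq g$ if
$f(n)\le Cg(Cn)$ for some $C$ and all $n\ge1$. The {\em rank} of a
CAT(0) space is the largest dimension of a flat in it.

A horosphere gives a coarse embedding of $\R^p$ in $\Hy^{p+1}$. So one
spare unit of rank in the target absorbs a Euclidean factor of any
dimension. It is natural to ask what happens when there is none to spare.

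\begin{question}
\label{q:main}
Let $X$ and $Y$ be symmetric spaces of noncompact type of the same rank.
If $X\times\R^p$ maps regularly to $Y\times\R^q$, must $p\le q$?
\end{question}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Since $\dim Y$ may be much larger than $\dim X$, the question is
not decided by asymptotic dimension.

\item In rank one the answer is yes, by work of Hume, Mackay and Tessera
\cite{HMT1}. For coarse embeddings with $q=0$ see also \cite{HS}. The
proof in \cite{HMT1} uses Poincar\'e profiles. As shown there, these
profiles are the same for all higher rank symmetric spaces and all
polycyclic groups of exponential growth.

\item For coarse embeddings, the case $q=0$ goes back to Gromov
\cite[7.$\mathrm E_2$]{Gr}. It was settled by Bensaid \cite{B} for
targets that are products of symmetric spaces and Euclidean buildings,
using linear filling inequalities above the rank.

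\item Bensaid also proved that the rank of $X$ is monotone under coarse
embeddings into proper cocompact CAT(0) spaces. The corresponding
question for regular maps is recorded as open in \cite{HMT2}, where it
is solved for maps between products of trees.
\end{enumerate}

We answer Question \ref{q:main} in every rank, and for a larger class of
targets. Let $F_2$ be the free group on two generators, and let $k\ge1$.

\begin{theorem}
\label{thm:cat0}
Let $Y$ be a proper CAT(0) space with cocompact isometry group. Suppose
that there is a regular map $F_2^k\times P\to Y\times Q$. Then
$\rank Y\ge k$, and if $\rank Y=k$ then $V_P\preccurlyeq V_Q$.
\end{theorem}

\begin{corollary}
\label{cor:lex}
Let $X$ be a product of symmetric spaces of noncompact type and thick
Euclidean buildings of bounded geometry with cocompact affine Weyl
group. Let $Y$ be as in Theorem \ref{thm:cat0}. If $X\times\R^p$ maps
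regularly to $Y\times\R^q$, then either $\rank X<\rank Y$, or
$\rank X=\rank Y$ and $p\le q$.
\end{corollary}

This is sharp. If $N>\max(1,p)$, then $F_2^k\times\Z^p$ maps regularly to
$(\Hy^N)^l\times\R^q$ if and only if $k<l$, or $k=l$ and $p\le q$.

Our next result concerns solvable targets. A Lie group $H$ is
{\em triangulable} if it is isomorphic to a closed connected group of
real upper triangular matrices. Every connected Lie group, and hence
every polycyclic group, is quasi-isometric to a triangulable group
\cite{C}. In a suitable basis, $\Ad(g)$ is triangular with diagonal
entries $e^{\beta(g)}$. The homomorphisms $\beta:H\to\R$ which occur are
the {\em weights} of $H$. Let $W(H)$ be the set of nonzero weights, and
$r(H)$ the dimension of its span.

\begin{theorem}
\label{thm:solv}
Let $H=E\rtimes D$ be triangulable, with $D$ nilpotent and with no zero
weight on the Lie algebra of $E$. Let $G$ be a triangulable group with
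Cartan subgroup $A$, or let $G=F_2^k$, $A=\Z^k$ and $r(G)=k$. Suppose
that there is a regular map $G\times P\to H\times Q$. Then
$r(G)\le r(H)$, and if $r(G)=r(H)$ then
\[
V_AV_P\preccurlyeq V_DV_Q .
\]
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item For example, neither $F_2\times\Z$ nor $\Sol\times\Z$ maps
regularly to a group $\R^n\rtimes\R$ defined by a diagonal action
without zero weights, however large $n$ is.

\item The inequality $r(G)\le r(H)$ holds for every triangulable $H$, by
Theorem \ref{thm:weights} below. We do not know whether the growth
inequality extends to targets such as the split oscillator group, whose
exponential radical has a zero weight.
\end{enumerate}

Finally, let $\Gamma=\Z^n\rtimes\Z^k$, where $\Z^k$ acts by matrices
diagonalizable over $\mathbb C$. The logarithms of the moduli of the
eigenvalues are homomorphisms $\Z^k\to\R$, the Lyapunov exponents. Let
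$l(\Gamma)$ be the number of nonzero exponents, counted up to positive
proportionality.

\begin{theorem}
\label{thm:factors}
The following are equivalent:
\begin{itemize}
\item[(a)] $\Gamma$ maps regularly to a product of $l$ Gromov hyperbolic
graphs of bounded degree and a graph of subexponential growth;
\item[(b)] $\Gamma$ embeds coarsely in a product of $l$ real hyperbolic
spaces and a Euclidean space;
\item[(c)] $l\ge l(\Gamma)$.
\end{itemize}
\end{theorem}

The case $l=1$ with a Euclidean factor follows from \cite{HMT1}; see
also \cite{T}. Note that $l(\Gamma)$ can be arbitrarily large for $k=2$.

In all of the proofs we replace the regular map by a stationary random
one, which is asymptotically linear along $A$. A volume count shows that
this linear part is nondegenerate. In equal rank it singles out one
flat, or one coset of $D$, in the target. Stationarity then keeps half
of $A\times P$ within a fixed distance of that set, and a second volume
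count finishes the proof.

\section{Regular maps respect weights}
\label{sec:weights}

We treat Lie groups and trees together. A {\em line} will mean $\R$, or
the additive group of a non-archimedean local field, with its normalized
absolute value $\|\cdot\|$.

\begin{defn}
Let $G$ be a solvable, compactly generated, locally compact group. A
{\em weight system} $(A,W)$ in $G$ consists of
\begin{enumerate}
\item a closed subgroup $A$, isomorphic to the product of a simply
connected nilpotent Lie group and some $\Z^j$;
\item a finite set $W$ of nonzero continuous homomorphisms $A\to\R$.
\end{enumerate}
We require that for each $\alpha\in W$ there is a closed subgroup
$U_\alpha$, isomorphic to a line and normalized by $A$, with
$\|xux\inv\|=e^{\alpha(x)}\|u\|$ for $x\in A$ and $u\in U_\alpha$.
\end{defn}

If $G$ is triangulable, we take $A$ to be a Cartan subgroup and restrict
$W(G)$ to $A$. Since $G=A[G,G]$, the restricted weights still span a
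space of dimension $r(G)$. By Lie's theorem each generalized weight
space of $A$ contains a common eigenvector, and this gives $U_\alpha$.

The group $\mathbb Q_2\rtimes\Z$ acts properly and cocompactly on the
trivalent tree. So $F_2^k$ is quasi-isometric to
$(\mathbb Q_2\rtimes\Z)^k$, which has a weight system with $A=\Z^k$ and
$k$ independent weights. We always replace $F_2^k$ by this group.

\begin{theorem}
\label{thm:weights}
Let $(A,W)$ be a weight system in $G$, and let $H$ be triangulable.
Suppose that there is a regular map $G\to H\times Q$. Then there is a
continuous homomorphism $m:A\to H/[H,H]$ such that every $\alpha\in W$
is a positive multiple of $\beta\circ m$ for some $\beta\in W(H)$.
\end{theorem}

\noindent{\bf Remark:} No relation between the ranks or the dimensions
of $G$ and $H$ is assumed. Preservation of weights under
quasi-isometries is part of the work of Eskin, Fisher and Whyte
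\cite{EFW} and of Peng \cite{P}. For quasi-isometric embeddings of
symmetric spaces of equal rank, Fisher and Whyte \cite{FW} proved that
walls go to walls.

\section{Geometry of the source and the target}
\label{sec:geometry}

Groups carry left invariant word metrics, and $|g|=d(1,g)$. The ball of
radius $n$ in $A$, for a word metric on $A$, is $B_A(n)$. The letters
$c$ and $C$ denote positive constants which may change from line to
line. A unit ball is an open ball of radius one.

\begin{lemma}
\label{lem:source}
Let $(A,W)$ be a weight system in $G$, let $s\in A$ and let
$\alpha\in W$.
\begin{itemize}
\item[(a)] If $g\in A$, then $d(s^n,gs^n)=o(|n|)$ as $n\to\pm\infty$. If
$u\in U_\alpha$, then $d(x,ux)$ is bounded on
$\{x\in A:\alpha(x)\ge0\}$, uniformly for bounded $u$.
\item[(b)] Suppose that $\alpha(s)=-\kappa<0$, and fix $r_0$. For $n\ge1$
there is a set $\Sigma_n$ of at least $ce^{\kappa n}$ elements
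$u\in U_\alpha$, with $\|u\|\le1$, such that the points $us^n$ are
$r_0$-separated.
\item[(c)] There are $s_1,\dots,s_q\in A$ such that, for $n\ge1$, every
$x\in B_A(n)$ is a product of at most $C$ factors, each of which either
has length at most $C$ or is a power $s_i^a$ with $|a|\le Cn$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Guivarc'h's estimate \cite{Gu}. An element of a simply connected
nilpotent Lie group has length $O(\rho)$ if and only if, for each $i$,
its exponential coordinates of depth $i$ in the lower central series are
$O(\rho^i)$.

For $g\in A$, the coordinates of depth $i$ of $s^{-n}gs^n$ are
$O(|n|^{i-1})$. Together with the identity
$\|x\inv ux\|=e^{-\alpha(x)}\|u\|$, this gives (a).

Since $U_\alpha$ is closed, there is $\rho$ such that its elements with
$\|u\|\ge\rho$ have length at least $r_0$. A maximal
$\rho e^{-\kappa n}$-separated subset of $\{\|u\|\le1\}$ gives (b).

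For (c), choose $s_i$ generating the abelianization cocompactly, and
work down the lower central series. At depth $i$ we must represent, up
to a bounded error, an integer combination of $i$-fold commutators of
the $s_j$ with coefficients $O(n^i)$. Expanding in base $n$, each
coefficient is a sum of boundedly many products of $i$ integers of size
$O(n)$. Each such product is realized by one commutator of powers. The
remainder lies deeper in the series and still has length $O(n)$.
\end{proof}

Now let $H$ be triangulable. The {\em height} is the projection
$h:H\to H/[H,H]\cong\R^p$. Weights factor through $h$, and we regard
them also as linear forms on $\R^p$. Exponentiating a linear section
gives a section $\sigma$ of $h$ with $|\sigma(v)|\le C(1+|v|)$.

Let $N\subset[H,H]$ be a connected normal subgroup of $H$. Choose a
basis $e_1,\dots,e_d$ of its Lie algebra such that each subspace
$\mathfrak n_j=\langle e_j,\dots,e_d\rangle$ is $H$-invariant. Let
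$\beta_j$ be the weight on $\mathfrak n_j/\mathfrak n_{j+1}$. For
$\nu\in N$, let $\nu_j$ be the $j$th coordinate of $\log\nu$, and put
$\|\nu\|=\max_j|\nu_j|$.

\begin{lemma}
\label{lem:target}
Let $b\in H$ and $\nu,w\in N$.
\begin{itemize}
\item[(a)] $\|\nu\|\le e^{C(|\nu|+1)}$, where $|\nu|$ is the length in
$H$. Also $\|b\inv\nu b\|\le e^{C(|b|+1)}\|\nu\|$.
\item[(b)] If $b$ lies in a fixed bounded set, then
\[
\bigl|(b\inv\nu b\,w)_j-e^{-\beta_j(b)}\nu_j\bigr|
\le C\bigl(1+\|w\|+\max_{i<j}|\nu_i|\bigr)^C .
\]
\item[(c)] For $r\ge1$, the set $\{\nu a:\|\nu\|\le e^r,\ |a|\le r\}$ is
covered by $e^{Cr}$ unit balls of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Matrix entries grow at most exponentially with word length, and $\log$
is a polynomial on unipotent matrices. This gives (a). Since $N$ acts
unipotently, $\mathfrak n_j$ is central modulo $\mathfrak n_{j+1}$. So
(b) follows from the Campbell--Hausdorff formula and the triangular form
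of $\Ad(b)$. For (c), use that $N$ has polynomial growth and $H$ has at
most exponential growth.
\end{proof}

The next lemma compares two copies of $A$ in $H$ which have the same
slope and agree on a half-space. They can separate only if some weight
of $H$ is aligned with that half-space. Here $N=[H,H]$.

\begin{lemma}[Propagation]
\label{lem:prop}
Let $\alpha:A\to\R$ and $m:A\to\R^p$ be continuous homomorphisms, with
$\alpha\ne0$. Assume that no $\beta_j\circ m$ is a positive multiple of
$\alpha$. Given $K$, there are $R$ and $M$ with the following property.
Let $n\ge1$ and $\eta\ge\log(n+2)$. Let $\gamma,\gamma':B_A(Rn)\to H$ be
maps such that
\begin{enumerate}
\item both maps send points at distance $t$ to points at distance at
most $Kt+K$;
\item $|h\gamma(x)-m(x)|\le\eta$ and $|h\gamma'(x)-m(x)|\le\eta$ for all
$x$;
\item $d(\gamma(x),\gamma'(x))\le K$ whenever $\alpha(x)\ge0$.
\end{enumerate}
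Then for each $x\in B_A(n)$ we have $\gamma(x)\inv\gamma'(x)=\nu a$, with
$\nu\in N$, $\|\nu\|\le e^{M\eta}$ and $|a|\le M\eta$.
\end{lemma}

\begin{proof}
Put $a(x)=\sigma(h\gamma'(x)-h\gamma(x))$ and
$\nu(x)=\gamma(x)\inv\gamma'(x)a(x)\inv$. Then $|a(x)|\le C\eta$ and
$\nu(x)\in N$. If $\alpha(x)\ge0$, then $\|\nu(x)\|\le e^{C\eta}$ by (3)
and Lemma \ref{lem:target}(a).

For each $j$ choose $s_j\in A$ with
\[
\alpha(s_j)<0,\qquad \beta_j(m(s_j))\ge0 .
\]
If $\beta_j\circ m$ is a nonpositive multiple of $\alpha$, any $s_j$ with
$\alpha(s_j)<0$ will do. Otherwise the two homomorphisms are
independent, so their joint image contains a lattice in $\R^2$ and meets
every open quadrant.

Given $x$, let $t\ge0$ be the least integer with
$\alpha(xs_j^{-t})\ge0$. Put $x_i=xs_j^{i-t}$ for $0\le i\le t$. There is
$L\ge1$ such that, if $x\in B_A(\rho)$ and $\rho\ge1$, then $t\le L\rho$
and all $x_i$ lie in $B_A(L\rho)$. Take $R=L^d$. We prove by induction on
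$j$ that
\[
|\nu_j(x)|\le e^{M_j\eta}\qquad\text{for } x\in B_A(L^{d-j}n).
\]

Let $b_i=\gamma(x_i)\inv\gamma(x_{i+1})$ and
$b_i'=\gamma'(x_i)\inv\gamma'(x_{i+1})$. These are bounded, and
\[
\nu(x_{i+1})=b_i\inv\nu(x_i)b_i\,w_i,\qquad
w_i=b_i\inv a(x_i)b_i'\,a(x_{i+1})\inv .
\]
The element $w_i$ lies in $N$ and has length at most $C\eta$, so
$\|w_i\|\le e^{C\eta}$. The points $x_i$ lie in $B_A(L^{d-j+1}n)$, where
the coordinates of index less than $j$ are already bounded. By Lemma
\ref{lem:target}(b),
\[
\bigl|\nu_j(x_{i+1})-e^{-\beta_j(b_i)}\nu_j(x_i)\bigr|\le e^{C\eta}.
\]
By (2), the product of the multipliers from $x_i$ to $x_t=x$ is
\[
e^{-\beta_j(h\gamma(x_t)-h\gamma(x_i))}
\le e^{-(t-i)\beta_j(m(s_j))+C\eta}\le e^{C\eta}.
\]
Since $\alpha(x_0)\ge0$, we get $|\nu_j(x)|\le(t+1)e^{C\eta}$. Finally
$t+1\le Cn\le e^{C\eta}$.
\end{proof}

For the last lemma let $H=E\rtimes D$ be as in Theorem \ref{thm:solv},
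with projection $\pi:H\to D$. Then $E\subset[H,H]$, and we use
coordinates on $N=E$. For $e\in E$ and $g\in H$ define $y_e(g)\in E$ by
\[
g=e\,\pi(g)\,y_e(g).
\]
Thus $y_e(g)$ is the displacement of $g$ from the coset $eD$, and
\begin{equation}
\label{eq:y}
y_e(gb)=\pi(b)\inv y_e(g)\,\pi(b)\;y_1(b).
\end{equation}
Call a sequence $(z_t)_{t\in\Z}$ in $E$ or $\R$ {\em tempered} if
$\log(2+\|z_t\|)=o(|t|)$. The following is the usual Lyapunov--Perron
construction.

\begin{lemma}[Tracking]
\label{lem:track}
Let $(g_t)_{t\in\Z}$ be a sequence in $H$ with $g_0=1$ and with bounded
increments $b_t=g_t\inv g_{t+1}$. Suppose that for every $\beta\in W(H)$
the ratio $\beta(g_t)/t$ has a nonzero limit as $|t|\to\infty$. Then the
recursion
\begin{equation}
\label{eq:rec}
z_{t+1}=\pi(b_t)\inv z_t\,\pi(b_t)\;y_1(b_t)
\end{equation}
has exactly one tempered solution in $E$. It depends measurably on
$(g_t)$, and it equals $y_e(g_t)$ with $e=z_0\inv$. If
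$d(g_t,g_t')=o(|t|)$, then $y_e(g'_t)$ is tempered as well.
\end{lemma}

\begin{proof}
We solve for one coordinate at a time. Suppose that the coordinates of
index less than $j$ have been found and are tempered. By Lemma
\ref{lem:target}(b), the $j$th coordinate $\zeta_t$ must satisfy
$\zeta_{t+1}=e^{-\beta_j(b_t)}\zeta_t+w_t$, where $(w_t)$ is a known
tempered sequence. Let $\lambda=\lim\beta_j(g_t)/t$. If $\lambda>0$, put
\[
\zeta_t=e^{-\beta_j(g_t)}\sum_{i<t}e^{\beta_j(g_{i+1})}w_i .
\]
For each small $\epsilon>0$ the $i$th term, including the prefactor, is
at most $C_\epsilon e^{-\lambda(t-i)+\epsilon(|t|+|i|)}$. So the series
converges and $(\zeta_t)$ is tempered. If $\lambda<0$, use
$-\sum_{i\ge t}$ instead. Two solutions differ by a multiple of
$e^{-\beta_j(g_t)}$, which is not tempered. This proves existence,
uniqueness and measurability.

By \eqref{eq:y}, the sequence $y_e(g_t)$ solves \eqref{eq:rec} and has
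initial value $e\inv$. The last assertion follows from \eqref{eq:y} with
$b=g_t\inv g_t'$, and Lemma \ref{lem:target}(a).
\end{proof}

\section{Proofs}
\label{sec:proofs}

In \S\ref{sub:avg} we construct the stationary map, and in
\S\ref{sub:diff} we find its linear part. The next three subsections
prove Theorems \ref{thm:weights}, \ref{thm:solv} and \ref{thm:cat0}. The
remaining results are deduced in \S\ref{sub:deduce}.

\subsection{Averaging}
\label{sub:avg}

Averaging over a compact space of maps is a method of Shalom \cite{Sh};
for regular maps see \cite{DKLT}.

Let $(A,W)$ be a weight system in $G$, and put $X=G\times P$. Let $Y$ be
either a triangulable group $H$ or a CAT(0) space as in Theorem
\ref{thm:cat0}. Let $\mathcal G$ be $H$ or $\Isom(Y)$, respectively.
Suppose that a regular map $X\to Y\times Q$ is given. Its first
coordinate $\omega:X\to Y$ has the following properties, for suitable
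$K$ and $r_0$ and with $v(n)=KV_Q(Kn)$.
\begin{itemize}
\item[(R1)] $d(\omega(x),\omega(x'))\le Kd(x,x')+K$ for all $x,x'$.
\item[(R2)] If $S\subset X$ is $r_0$-separated and has diameter at most
$n$, where $n\ge1$, then $\omega$ sends at most $v(n)$ points of $S$
into any unit ball.
\end{itemize}
Property (R2) holds because the second coordinate sends $S$ into a ball
of radius $Cn$ in $Q$. Note that $\log v(n)=o(n)$.

Both properties pass to pointwise limits. Let $\Omega$ be the set of all
maps satisfying them, with the topology of pointwise convergence, modulo
$\mathcal G$. The action of $\mathcal G$ on $Y$ is proper and cocompact,
so $\Omega$ is a compact Hausdorff space by Tychonoff's theorem. The
group $X$ acts on the right by $(\omega g)(x)=\omega(gx)$.

Let $\Gamma_0\subset X$ be generated by $A$, $P$ and the $U_\alpha$. It
is amenable as an abstract group. Fix an extreme point $\mu$ of the set
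of $\Gamma_0$-invariant Radon probability measures on $\Omega$. A
measurable function which is almost everywhere invariant under each
element of $\Gamma_0$ is then almost everywhere constant.

We will use invariance of $\mu$ in the following form. If
$S\subset\Gamma_0$ is finite and $B\subset\Omega$ is measurable, then
\begin{equation}
\label{eq:avg}
\int_\Omega\#\{g\in S:\omega g\in B\}\,d\mu(\omega)=\mu(B)\,\#S .
\end{equation}

When $Y=H$, we represent each class by the map with $\omega(1)=1$. Then
$b(g,\omega)=h(\omega(g))$ is a cocycle:
$b(gg',\omega)=b(g,\omega)+b(g',\omega g)$. So
\[
m(g)=\int_\Omega b(g,\omega)\,d\mu(\omega)
\]
is a homomorphism on $\Gamma_0$. It is bounded on bounded sets, and
therefore continuous on $A$.

\subsection{Differentiation}
\label{sub:diff}

The two lemmas below are an ergodic form of the coarse differentiation
of Eskin, Fisher and Whyte \cite{EFW}. For the second, compare Austin
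\cite{Au}.

\begin{lemma}
\label{lem:slope}
Let $s\in A$. There is a constant $\ell(s)$ such that, almost surely,
$d(\omega(1),\omega(s^n))/|n|\to\ell(s)$ as $n\to\pm\infty$. If $Y=H$,
then almost surely $b(s^n,\omega)/n\to m(s)$ as $n\to\pm\infty$.
\end{lemma}

\begin{proof}
By the theorems of Kingman and Birkhoff, the limits exist almost surely,
and the forward and backward limits agree. We show that they are
invariant by Hopf's argument. Let $g$ belong to $A$, to $P$ or to some
$U_\alpha$. By Lemma \ref{lem:source}(a), and since $P$ commutes with
$s$, we have $d(s^n,gs^n)=o(|n|)$ in at least one of the two directions.
By (R1), the limit in that direction is the same for $\omega$ and
$\omega g$. So the limits are invariant under $\Gamma_0$, hence
constant. Integration identifies the second constant as $m(s)$.
\end{proof}

\begin{lemma}
\label{lem:linear}
Let $Y=H$, and put
$\Delta_n(\omega)=\sup_{x\in B_A(n)}|b(x,\omega)-m(x)|$. Then
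$\int\Delta_n\,d\mu=o(n)$.
\end{lemma}

\begin{proof}
The function $\varphi(x)=\int|b(x,\omega)-m(x)|\,d\mu$ is subadditive on
$A$ and bounded on bounded sets. By Lemma \ref{lem:slope} and dominated
convergence, $\varphi(s^n)=o(|n|)$ for each $s$. By Lemma
\ref{lem:source}(c), it follows that $\sup_{B_A(n)}\varphi=o(n)$.

The group $A$ is doubling at large scales. So for large $n$, the ball
$B_A(n)$ has an $\epsilon n$-net whose size $N(\epsilon)$ does not depend
on $n$. By (R1),
\[
\int\Delta_n\,d\mu\le N(\epsilon)\sup_{B_A(n)}\varphi+C\epsilon n+C .
\]
Let $n\to\infty$, and then $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}
\label{sub:weights}

We show that the homomorphism $m$ of \S\ref{sub:avg} has the required
property, for any $P$. Suppose that it fails for $\alpha\in W$. Choose
$s\in A$ with $\alpha(s)=-\kappa<0$, and let $a\ge1$ be its length in
$A$. Let $\Sigma_n$ be as in Lemma \ref{lem:source}(b), and let $R$ and
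$M$ be given by Lemma \ref{lem:prop}.

Fix $\epsilon>0$ and put $B=\{\Delta_{Ran}\le\epsilon n\}$. By Lemma
\ref{lem:linear}, $\mu(B)\ge9/10$ for large $n$. By \eqref{eq:avg} and
Markov's inequality, there is $\omega\in B$ such that $\omega u\in B$ for
at least half of the $u\in\Sigma_n$. For such a $u$, consider
\[
\gamma(x)=\omega(x),\qquad \gamma'(x)=\omega(ux),\qquad x\in B_A(Ran).
\]
We have $h\gamma'(x)=b(u,\omega)+b(x,\omega u)$, and $b(u,\omega)$ is
bounded. So condition (2) of Lemma \ref{lem:prop} holds with
$\eta=2\epsilon n$, once $n$ is large. Conditions (1) and (3) follow from
(R1) and Lemma \ref{lem:source}(a), with a constant independent of $u$,
$n$ and $\epsilon$.

Apply Lemma \ref{lem:prop} at $x=s^n$, and then Lemma
\ref{lem:target}(c). All these points $\omega(us^n)$ lie in one set which
is covered by $e^{C\epsilon n}$ unit balls, with $C$ independent of
$\epsilon$. The points $us^n$ are $r_0$-separated and lie within distance
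$Cn$ of each other. So (R2) gives
\[
ce^{\kappa n}\le e^{C\epsilon n}v(Cn)
\]
for all large $n$. This is false when $C\epsilon<\kappa$. \qed

\subsection{Proof of Theorem \ref{thm:solv}}
\label{sub:solv}

By \S\ref{sub:weights}, the linear map $\beta\mapsto\beta\circ m$ sends
the span of $W(H)$ onto a space containing $W$. Hence $r(G)\le r(H)$.
Suppose that equality holds. Then this linear map is injective, so we can
choose $s\in A$ with $\beta(m(s))\ne0$ for all $\beta\in W(H)$.

By Lemma \ref{lem:slope}, Lemma \ref{lem:track} applies almost surely to
the sequence $g_t=\omega(s^t)$. Let $z(\omega)\in E$ be the value of the
tempered solution at $t=0$, and put $e(\omega)=z(\omega)\inv$. We claim
that for each $\lambda\in A\times P$, almost surely,
\begin{equation}
\label{eq:stationary}
y_{e(\omega)}(\omega(\lambda))=z(\omega\lambda).
\end{equation}
Indeed, $d(\omega(s^t),\omega(\lambda s^t))=o(|t|)$ by Lemma
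\ref{lem:source}(a). So the sequence $y_{e(\omega)}(\omega(\lambda s^t))$
is tempered. By \eqref{eq:y} it solves the recursion \eqref{eq:rec}
associated with $\omega\lambda$. Uniqueness gives \eqref{eq:stationary}.

Choose $M$ such that $\mu\{\|z\|\le M\}\ge1/2$. It does not depend on
$n$. Let $S$ be a maximal subset of $B_A(n)\times B_P(n)$ which is
$r_0$-separated in $X$. Since $A\times P$ is closed in $X$, we have
$\#S\ge cV_A(n)V_P(n)$. By \eqref{eq:avg} and \eqref{eq:stationary},
there is $\omega$ such that at least half of the $\lambda\in S$ satisfy
\[
\omega(\lambda)\in e(\omega)\,B_D(Cn)\,\{y\in E:\|y\|\le M\}.
\]
Here we used that $\pi$ is Lipschitz. The set on the right is covered by
$CV_D(Cn)$ unit balls. By (R2),
\[
V_A(n)V_P(n)\le CV_D(Cn)\,v(Cn),
\]
which is the assertion. \qed

\subsection{Proof of Theorem \ref{thm:cat0}}
\label{sub:cat0}

Here $A=\Z^k$, written additively, and $W$ consists of $k$ independent
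weights. We use the basic CAT(0) geometry of \cite{BH} and three further
results.

\begin{itemize}
\item {\em Karlsson--Margulis} \cite{KM}. Suppose that an integrable
cocycle of isometries of a complete CAT(0) space, over an ergodic
transformation, has drift $\ell>0$. Then almost every orbit $(y_n)$
satisfies $d(y_n,\gamma(\ell n))=o(n)$ for some geodesic ray $\gamma$.
\item {\em Kleiner} \cite[Theorem C]{K}. If $Y$ is a proper cocompact
CAT(0) space, then its Tits boundary $\partial_TY$ has geometric
dimension $\rank Y-1$.
\item {\em Leeb} \cite[Proposition 2.1]{L}. If $Y$ is a proper CAT(0)
space, then a unit sphere in $\partial_TY$ which does not bound a unit
hemisphere is the boundary of a flat.
\end{itemize}

\begin{step}
The function $\ell$ of Lemma \ref{lem:slope} extends to a norm on $\R^k$.
\end{step}

We have $\ell(s)=\lim\frac1n\int d(\omega(0),\omega(ns))\,d\mu$. So $\ell$
is homogeneous and subadditive, and it extends to a seminorm. Choose
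$\theta$ so that, for $r\ge1$, balls of radius $r$ in $Y$ are covered by
$e^{\theta r}$ unit balls.

Let $\alpha(s)=-\kappa<0$ and $\epsilon>0$. For large $n$, the event
$d(\omega(0),\omega(ns))\le(\ell(s)+\epsilon)n$ has measure at least
$1/2$. Apply \eqref{eq:avg} to $\Sigma_n$. For some $\omega$, half of the
separated points in Lemma \ref{lem:source}(b) are sent into one ball of
radius $(\ell(s)+\epsilon)n+C$. By (R2),
\[
ce^{\kappa n}\le e^{\theta(\ell(s)+\epsilon)n+C}v(Cn).
\]
Hence $\ell(s)\ge|\alpha(s)|/\theta$ for all $s\in\Z^k$ and
$\alpha\in W$. Since the weights are independent, $\ell$ is a norm.

\begin{step}
Almost every $\omega$ determines a unit sphere $S_\omega$ of dimension
$k-1$ in $\partial_TY$, and $S_{\omega\lambda}=S_\omega$ for
$\lambda\in\Z^k\times P$.
\end{step}

Restrict all maps to the countable group $\Z^k\times P$. The resulting
quotient of $\Omega$ is compact and metrizable, so we can choose
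representatives measurably, with $\omega(0)$ in a fixed compact set. For
$s\in\Z^k$, choose measurably an isometry carrying the representative of
$\omega s$ to the translate of the representative of $\omega$. These
isometries generate a bounded cocycle, whose orbits stay at bounded
distance from the sequences $\omega(ns)$.

Apply the theorem of Karlsson and Margulis on each ergodic component.
Almost surely, for every $s\ne0$ there is a ray $\gamma_s$ from
$\omega(0)$, with endpoint $\xi_s$, such that
\[
d\bigl(\omega(ns),\gamma_s(\ell(s)n)\bigr)=o(n).
\]
Let $\mathcal C$ be the Euclidean cone over $\partial_TY$, a complete
CAT(0) space. Let $\Phi(s)\in\mathcal C$ be the point at radius $\ell(s)$
in direction $\xi_s$, and let $\Phi(0)$ be the vertex. By
\cite[II.9.8]{BH},
\[
d(\Phi(s),\Phi(s'))=\lim_{n\to\infty}\frac1n\,d(\omega(ns),\omega(ns')).
\]
By invariance of $\mu$, the quotient on the right converges in
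probability to $\ell(s-s')$. So $\Phi$ is almost surely an isometric
embedding of $(\Z^k,\ell)$. It commutes with multiplication by positive
integers, so it extends to a positively homogeneous isometric embedding
of $(\R^k,\ell)$.

Geodesics in $\mathcal C$ are unique, so the image is convex. Thus
$(\R^k,\ell)$ is CAT(0), and therefore Euclidean. The image of its unit
sphere is $S_\omega$. The sequences $\omega(ns)$ and
$(\omega\lambda)(ns)$ are at bounded distance, because $\lambda$ commutes
with $s$. So they determine the same $\xi_s$. This proves Step 2, and
Kleiner's theorem now gives $\rank Y\ge k$.

\begin{step}
If $\rank Y=k$, then $V_P\preccurlyeq V_Q$.
\end{step}

The sphere $S_\omega$ bounds a flat. For $k\ge2$ this follows from Leeb's
result, since by Kleiner's theorem $\partial_TY$ contains no hemisphere
of dimension $k$. For $k=1$ the space $Y$ is Gromov hyperbolic
\cite[III.H.1.5]{BH}, so any two boundary points are joined by a line.

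Two flats with boundary $S_\omega$ are parallel, and bound a strip
$\R^k\times[0,L]$. The width $L$ is at most a constant $L_0$ depending
only on $Y$. Otherwise, by cocompactness, a limit of translates of such
strips would be a flat of dimension $k+1$.

Let $\delta(\omega)<\infty$ be the distance from $\omega(0)$ to the union
of the flats with boundary $S_\omega$. It does not depend on the
representative of $\omega$. It is measurable, since the flats meeting a
compact set form a compact family. By Step 2, $\delta(\omega\lambda)$ is
the distance from $\omega(\lambda)$ to the same union.

Choose $M$ with $\mu\{\delta\le M\}\ge1/2$. Let $S$ be a maximal
$r_0$-separated subset of $B_{\Z^k}(n)\times B_P(n)$, so that
$\#S\ge cn^kV_P(n)$. By \eqref{eq:avg}, some $\omega$ sends half of $S$ to
within $M+L_0$ of a single $k$-dimensional flat. These points are also
within $Cn$ of $\omega(0)$, so they are covered by $Cn^k$ unit balls. By
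(R2), $n^kV_P(n)\le Cn^kv(Cn)$. \qed

\subsection{Deduction of the remaining results}
\label{sub:deduce}

\begin{proof}[Proof of Corollary \ref{cor:lex}]
By the theorem of Bensaid and Nguyen \cite{BN}, a space $X$ of rank $k$
as in the corollary contains a quasi-isometrically embedded product of
$k$ trivalent trees. Apply Theorem \ref{thm:cat0} with $P=\Z^p$ and
$Q=\Z^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factors}]
The space $\R^n$ splits into lines and planes on which $\Z^k$ acts by
similarities. Let $\chi_1,\dots,\chi_n$ be the exponents, listed with
multiplicity and extended linearly to $\R^k$. Then $\Gamma$ acts
properly, cocompactly and isometrically on $\R^n\times\R^k$ with the
metric $\sum_ie^{-2\chi_i(a)}dx_i^2+da^2$. This is a left invariant
metric on the triangulable group $G=\R^n\rtimes\R^k$ with diagonal
weights $\chi_i$. So we may replace $\Gamma$ by $G$.

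Clearly (b) implies (a). Assume (a). By the theorem of Bonk and Schramm
\cite{BS}, each hyperbolic factor embeds quasi-isometrically in some
$\Hy^N$. This space is isometric to a triangulable group
$\R^{N-1}\rtimes\R$ with one nonzero weight. The product of $l$ such
groups has $l$ nonzero weights. By Theorem \ref{thm:weights}, the nonzero
$\chi_i$ lie on at most $l$ rays. This is (c).

Assume (c). For each ray spanned by an exponent, choose a generator
$\chi$. Let $V_\chi\subset\R^n$ be the sum of the weight spaces on that
ray, and let $V_0$ be the zero weight space. The action on $V_\chi$
factors through $\chi$, and defines a group $V_\chi\rtimes\R$ with
positive weights. Such a group is Gromov hyperbolic, so by \cite{BS} it
embeds quasi-isometrically in a real hyperbolic space. The natural
homomorphism
\[
G\longrightarrow\prod_\chi(V_\chi\rtimes\R)\times V_0\times\R^k
\]
is injective with closed image, so it is a coarse embedding. This
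gives (b).
\end{proof}

\begin{thebibliography}{HMT2}

\bibitem[Au]{Au} T. Austin, Integrable measure equivalence for groups of
polynomial growth, {\em Groups Geom. Dyn.} 10 (2016).

\bibitem[B]{B} O. Bensaid, Coarse embeddings of symmetric spaces and
Euclidean buildings, arXiv:2201.06442.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, {\em Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[BN]{BN} O. Bensaid and T. Nguyen, Embedding products of trees
into higher rank, arXiv:2405.02226.

\bibitem[BS]{BS} M. Bonk and O. Schramm, Embeddings of Gromov hyperbolic
spaces, {\em Geom. Funct. Anal.} 10 (2000).

\bibitem[BST]{BST} I. Benjamini, O. Schramm and \'A. Tim\'ar, On the
separation profile of infinite graphs, {\em Groups Geom. Dyn.} 6 (2012).

\bibitem[C]{C} Y. de Cornulier, Dimension of asymptotic cones of Lie
groups, {\em J. Topol.} 1 (2008).

\bibitem[DKLT]{DKLT} T. Delabie, J. Koivisto, F. Le Ma\^itre and
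R. Tessera, Quantitative measure equivalence between amenable groups,
arXiv:2002.00719.

\bibitem[EFW]{EFW} A. Eskin, D. Fisher and K. Whyte, Quasi-isometries and
rigidity of solvable groups, {\em Pure Appl. Math. Q.} 3 (2007).

\bibitem[FW]{FW} D. Fisher and K. Whyte, Quasi-isometric embeddings of
symmetric spaces, {\em Geom. Topol.} 22 (2018).

\bibitem[Gr]{Gr} M. Gromov, {\em Asymptotic invariants of infinite
groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Gu]{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des
fonctions harmoniques, {\em Bull. Soc. Math. France} 101 (1973).

\bibitem[HMT1]{HMT1} D. Hume, J. Mackay and R. Tessera, Poincar\'e
profiles of Lie groups and a coarse geometric dichotomy, {\em Geom.
Funct. Anal.} 32 (2022).

\bibitem[HMT2]{HMT2} D. Hume, J. Mackay and R. Tessera, Asymptotic
dimension for covers with controlled growth, arXiv:2303.01969.

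\bibitem[HS]{HS} D. Hume and A. Sisto, Groups with no coarse embeddings
into hyperbolic groups, {\em New York J. Math.} 23 (2017).

\bibitem[K]{K} B. Kleiner, The local structure of length spaces with
curvature bounded above, {\em Math. Z.} 231 (1999).

\bibitem[KM]{KM} A. Karlsson and G. Margulis, A multiplicative ergodic
theorem and nonpositively curved spaces, {\em Comm. Math. Phys.} 208
(1999).

\bibitem[L]{L} B. Leeb, {\em A characterization of irreducible symmetric
spaces and Euclidean buildings of higher rank by their asymptotic
geometry}, Bonner Math. Schriften 326, 2000.

\bibitem[P]{P} I. Peng, Coarse differentiation and quasi-isometries of a
class of solvable Lie groups I, II, {\em Geom. Topol.} 15 (2011).

\bibitem[Sh]{Sh} Y. Shalom, Harmonic analysis, cohomology, and the
large-scale geometry of amenable groups, {\em Acta Math.} 192 (2004).

\bibitem[T]{T} R. Tessera, On coarse embeddings of amenable groups into
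hyperbolic graphs, arXiv:2010.07205.

\end{thebibliography}

\end{document}
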